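# Logarithmic growth in the Wiener algebra: the Beurling–Helson theorem at the critical rate, and the Littlewood–Gowers problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a continuous circle map satisfies $\|e^{in\varphi}\|_A=O(\log|n|)$ if and only if it is piecewise affine. This confirms a conjecture of Lebedev on $C^1$ maps. On $\mathbb T^m$ we prove a sharp averaged lower bound of order $\log^m n$ for every continuous phase with a strict local extremum. We also prove a regularity theorem for functions of small Wiener norm. It shows that a subset of $\mathbb Z/p\mathbb Z$ of density bounded away from $0$ and $1$ has Wiener norm at least $c\log p/(\log\log p)^2$. The exponent of $\log p$ is optimal, and the previous exponent was $1/2$.

## 1. Introduction

For a function $f$ on a compact abelian group, $\|f\|=\sum_\xi|\hat f(\xi)|\in[0,\infty]$ is its Wiener norm. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. A *phase* on $\mathbb T^m$ is a continuous $\varphi:\mathbb R^m\to\mathbb R$ such that $e^{i\varphi}$ is $2\pi$-periodic in each variable. The letters $c,C$ denote positive absolute constants.

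### Previous results

Beurling and Helson [BH] proved that a phase on $\mathbb T$ with $\|e^{in\varphi}\|=O(1)$ is affine. Kahane [K, Ch. VI] showed that piecewise affine phases satisfy $\|e^{in\varphi}\|=O(\log|n|)$, and conjectured that $o(\log|n|)$ forces $\varphi$ to be affine. After progress by Lebedev [L4], Konyagin and Shkredov [KS] and Sanders [S2], Ohrysko [O] recently proved this conjecture. His lower bound is for averages over $n$, and it does not distinguish piecewise affine phases from other nonaffine phases.

For every $\gamma(n)\to\infty$, Lebedev [L1, L2] constructed nonaffine $C^1$ phases with $\|e^{in\varphi}\|=O(\gamma(n)\log n)$. He suggested in [L1] that this rate is the slowest possible. On $\mathbb T^m$ he constructed $C^1$ phases with nowhere degenerate gradient and growth $O(\gamma(n)\log^m n)$ [L3, Corollary 4]. The lower bounds of [L2, L3] depend on the modulus of continuity of $\nabla\varphi$ and can grow arbitrarily slowly.

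The arguments of [L4, KS] rest on the Littlewood–Gowers problem. It asks for the least value of $\|1_A\|$ when $A\subset\mathbb Z/p\mathbb Z$ has density bounded away from $0$ and $1$. Intervals give order $\log p$, which is conjectured to be the minimum. Green and Konyagin [GK] proved the lower bound $(\log p)^{1/3-o(1)}$. The best previous bound I know is Sanders's $(\log p)^{1/2}(\log\log p)^{-3/2}$ [S1].

### New results

Define the averages
$$P_N(\varphi)=\sum_{n\in\mathbb Z}\frac{N}{N^2+n^2}\,\|e^{in\varphi}\|.$$
If $\|e^{in\varphi}\|=O(\log^m|n|)$ as $|n|\to\infty$, then all these norms are finite by submultiplicativity, and $P_N=O(\log^mN)$.

**Theorem 1.** *For a phase $\varphi$ on $\mathbb T$ the following are equivalent:*

(a) *$\varphi$ is piecewise affine, with finitely many pieces per period;*

(b) *$\|e^{in\varphi}\|=O(\log|n|)$;*

(c) *$\liminf_{N\to\infty}P_N(\varphi)/\log N<\infty$.*

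In particular, no nonaffine $C^1$ phase has growth $O(\log|n|)$, as Lebedev expected.

Call $x_0$ a *tip* of $\varphi$ if $\varphi-\ell$ has a strict local extremum at $x_0$ for some affine function $\ell$.

**Theorem 2.** *Let $\varphi$ be a phase on $\mathbb T^m$ with a tip $x_0$.*

(i) *$\liminf_{N\to\infty} P_N(\varphi)/\log^mN$ is at least a positive constant depending only on $m$.*

(ii) *If $\varphi$ is differentiable at $x_0$, or $x_0$ is a limit of other tips, then $P_N(\varphi)/\log^mN\to\infty$.*

Both parts are sharp. If $\varphi_0$ is a nonaffine phase on $\mathbb T$, then $\varphi_0(x_1)+\dots+\varphi_0(x_m)$ has a tip (Lemma 11), and its norms are $\|e^{in\varphi_0}\|^m$. A piecewise affine $\varphi_0$ attains the order in (i). Lebedev's $C^1$ examples in [L3] also have this form, so the divergence in (ii) can be arbitrarily slow.

The next result requires no averaging.

**Theorem 3.** *If $\varphi$ is a nonaffine, absolutely continuous phase on $\mathbb T$, then for every $n\ge3$,*
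$$\|e^{in\varphi}\|\ge c_\varphi\,\frac{\log n}{(\log\log n)^2}.$$

**Theorem 4.** *If $p\ge3$ is prime and $A\subset\mathbb Z/p\mathbb Z$ has density $\alpha\le1/2$, then*
$$\|1_A\|\ge c\,\alpha\,\frac{\log p}{(\log\log p)^2}.$$

Theorems 3 and 4 follow from a regularity theorem.

**Theorem 5.** *Let $G$ be a compact abelian group with Haar probability measure $|\cdot|$. Let $K\ge2$ and $0<\varepsilon<1$, and let $a_\xi\ge0$ $(\xi\in\hat G)$ have sum at most $K$. Let $\mathcal F$ be the set of continuous $f:G\to[-1,1]$ with $|\hat f(\xi)|\le a_\xi$ for all $\xi$. There are a probability measure $\beta$ on $G$ and a closed set $B\subset G$ with*
$$|B|\ge\exp\big(-C(K/\varepsilon)\log^2(K/\varepsilon)\big)$$
*such that every $f\in\mathcal F$ and its average $u(x)=\int f(x+y)\,d\beta(y)$ satisfy:*

(i) *$\int|f(x+y)-u(x)|^2\,d\beta(y)\le\varepsilon$ for every $x\in G$;*

(ii) *$|u(x+t)-u(x)|\le\varepsilon$ for every $x\in G$ and $t\in B$;*

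(iii) *$\int_G|f-u|^2\le\varepsilon$.*

For fixed $\varepsilon$, the corresponding theorem of [S1] has $K^{2+o(1)}$ in the exponent.

I do not remove the double logarithms in Theorems 3 and 4. Theorem 2 does not treat phases without tips. Sections 2–4 prove Theorems 1 and 2. Sections 5–6 are independent of them and prove Theorems 3–5.

## 2. Three inequalities

For $f(z)=\int e^{i\xi\cdot z}d\mu(\xi)$ on $\mathbb R^d$, let $\|f\|$ be the total variation of $\mu$. This is the Wiener norm when $f$ is periodic. It is submultiplicative, dominates $\sup|f|$, and does not increase under composition with affine maps. Let $A_c(\mathbb R^d)$ be the space of compactly supported functions of finite norm.

For $f\in A_c(\mathbb R^k\times\mathbb R^l)$ put $f_\zeta(z)=(2\pi)^{-l}\int f(z,x)e^{-i\zeta\cdot x}dx$. By Fubini's theorem,
$$\|f\|=\int\|f_\zeta\|\,d\zeta,\qquad \|f(z,\cdot)\|=\int|f_\zeta(z)|\,d\zeta.\tag{1}$$

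**Lemma 6.** *Let $f\in A_c(\mathbb R\times\mathbb R^l)$ and $t_1<\dots<t_J$.*

(a) *Suppose the $t_j$ lie in a progression $s+\delta\mathbb Z$, and $f(t,\cdot)=0$ at all its other points. Then $\sum_j\|f(t_j,\cdot)\|/j\le C\|f\|$.*

(b) *Suppose $f(t,\cdot)=0$ for $t<0$, $t_1>0$, and $t_{j+1}>2t_j$. Then $\sum_j\|f(t_j,\cdot)\|\le C\sqrt J\,\|f\|$.*

*Proof.* By (1) we may take $l=0$. The values of $f$ on a progression are the coefficients of a trigonometric polynomial of $L^1(\mathbb T)$ norm at most $\|f\|$.

Thus (a) is the McGehee–Pigno–Smith inequality [MPS]: for integers $n_1<n_2<\cdots$,
$$\sum_j|c_j|/j\le C\Big\|\sum_jc_je^{in_j\theta}\Big\|_{L^1}.$$
Paley's inequality [P] states that $(\sum_j|c_{n_j}|^2)^{1/2}\le C\|\sum_{n\ge0}c_ne^{in\theta}\|_{L^1}$ when $n_{j+1}>2n_j>0$. For (b), apply it on $\delta\mathbb Z$ with $n_j=\lfloor t_j/\delta\rfloor$, let $\delta\to0$, and use Cauchy–Schwarz. ∎

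The third inequality will take the place of a smoothness assumption.

**Lemma 7.** *Let $f\in A_c(\mathbb R\times\mathbb R^l\times\mathbb R)$. For $1\le j\le J$, let $y_j\in\mathbb R$ and let $E_j,S_j\subset\mathbb R$ have finite positive measure. Suppose that $\|f(t,\cdot,y_j)\|$ is at least $1$ for $t\in E_j$ and is $0$ for $t\notin S_j$. If $|E_i|\ge J^4|S_j|$ whenever $i>j$, then $J\le3\|f\|$.*

*Proof.* By (1) it suffices to prove
$$\sum_j\frac1{|E_j|}\int_{E_j}|g(t,y_j)|\,dt\le3\|g\|\tag{2}$$
for $g\in A_c(\mathbb R^2)$ with $g(\cdot,y_j)=0$ off $S_j$. Write $g(t,y_j)=\int g_j(\xi)e^{i\xi t}d\xi$. Then $|g_j|\le\|g\||S_j|/2\pi$. Also $|g_j(\xi)|\le\omega(\xi):=\int|\hat g(\xi,\eta)|d\eta$, where $\int\omega=\|g\|$.

Choose unimodular functions $\sigma_j$ with $\sigma_j(t)g(t,y_j)\ge0$, and put
$$b_j(\xi)=\frac1{|E_j|}\int_{E_j}\sigma_j(t)e^{i\xi t}dt,\qquad \Omega_j=\{|b_j|>1/J\}.$$
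Then $|b_j|\le1$, and $|\Omega_j|\le2\pi J^2/|E_j|$ by Plancherel.

The $j$th term in (2) is $\int g_jb_j$. The complement of $\Omega_j$ contributes at most $\|g\|/J$. So does $\bigcup_{i>j}\Omega_i$, by the uniform bound on $g_j$. The rest is at most the integral of $\omega$ over $\Omega_j\setminus\bigcup_{i>j}\Omega_i$. These last sets are disjoint, so (2) follows. ∎

## 3. The lower bound near a tip

As in [S2], we work with the graph of $\varphi$. Ohrysko [O] applies a Littlewood-type inequality to the values of $\varphi$. We apply one in every coordinate, in the spirit of Hanson [H].

Call $(f,\phi,Y)$ *admissible in dimension $m$* if $\phi:\mathbb R^m\to\mathbb R$ is continuous and tends to $+\infty$ at infinity, $f\in A_c(\mathbb R^m\times\mathbb R)$, and for all $y\le Y$,
$$f(x,y)=0\ \text{ if } y<\phi(x)-1,\qquad f(x,y)=1\ \text{ if } y=\phi(x).$$

**Proposition 8.** *There are $c_m>0$ and $C_m\ge1$ with the following property. If $(f,\phi,Y)$ is admissible and $L\ge\max(4,\|f\|)$, then*
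$$\|f(\cdot,y)\|\ge c_m\log^{m-1}L$$
*for all $y\in[\min\phi,Y]$ outside a set of measure at most $L^{C_m}$.*

*Proof.* For $m=1$, the intermediate value theorem gives $\|f(\cdot,y)\|\ge1$ throughout the interval.

Let $m\ge2$, and translate so that $\min\phi=0$. Write $x=(t,x')$ with $t\in\mathbb R$, and put
$$\psi(t)=\min_{x'}\phi(t,x'),\qquad D(y)=|\{\psi\le y\}|,\qquad H(t,y)=\|f(t,\cdot,y)\|.$$
The functions $\psi$ and $H$ are continuous. The function $D$ is finite, nondecreasing, right-continuous and unbounded, and it is positive for $y>0$. For $y\le Y$ we have $H(t,y)\ge1$ if $\psi(t)\le y$, and $H(t,y)=0$ if $\psi(t)>y+1$.

*Step 1: $D$ passes through few scales.* Put $J=\lfloor3L\rfloor+1\le L^2$. Define
$$y_1=1,\qquad y_{j+1}=\min\{y:D(y)\ge L^8D(y_j+1)\}.$$
Then $y_{j+1}>y_j+1$. If $y_J\le Y$, Lemma 7 with $E_j=\{\psi\le y_j\}$ and $S_j=\{\psi\le y_j+1\}$ would give $J\le3L$. Hence $y_J>Y$. So $[0,Y]$ is covered by $J$ unit intervals together with the intervals $I_j=[y_j,y_{j+1}-1)$, $j<J$.

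*Step 2: most heights have few exceptional points.* Let
$$Z=\{(t,y):\ \psi(t)-1\le y\le Y,\ \ H(t,y)<c_{m-1}\log^{m-2}L\}.$$
Each triple $(f(t,\cdot,\cdot),\phi(t,\cdot),Y)$ is admissible in dimension $m-1$. By induction, each section of $Z$ with $t$ fixed has measure at most $R=L^{C_{m-1}}+1$.

Write $Z^y=\{t:(t,y)\in Z\}$, and call $y$ *good* if $|Z^y|\le D(y+1)/L$. By Fubini's theorem,
$$\int_{I_j}|Z^y|\,dy\le R\,|\{\psi<y_{j+1}\}|\le RL^8D(y_j+1).$$
So the points of $I_j$ that are not good have measure at most $RL^9$. Those of $[0,Y]$ have measure at most $J(1+RL^9)\le L^{C_m}$, for a suitable $C_m$.

*Step 3: good heights have large norm.* Let $y\in[0,Y]$ be good and let $S=\{\psi\le y+1\}$. Take a random translate of the progression with step $|S|/L$. Let $n_S$ and $n_Z$ count its points in $S$ and in $Z^y$. Then $\mathbb En_S=L$ and $\mathbb En_Z\le1$, so some translate has $n_S\ge\frac L2(n_Z+1)$. Lemma 6(a) gives
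$$C\|f(\cdot,y)\|\ge c_{m-1}\log^{m-2}L\sum_{j=n_Z+1}^{n_S}\frac1j\ge c_{m-1}\log^{m-2}L\cdot\log\frac L2 .$$
Since $\log(L/2)\ge\frac12\log L$, the induction is complete. ∎

**Corollary 9.** *If $(f,\phi,Y)$ is admissible, $\min\phi=0$, and $Y$ is large in terms of $m$, then $\|f\|\ge c_m'\log^mY$.*

*Proof.* Put $L=Y^{1/(2C_m)}$. We may assume $\|f\|\le L$. The exceptional set in Proposition 8 then has measure at most $\sqrt Y$, so some translate of $\mathbb Z$ meets it in at most $\sqrt Y$ points.

List the points $y\ge-1$ of this translate in increasing order. Among the first $\lfloor Y\rfloor$, all but at most $\sqrt Y+1$ satisfy $\|f(\cdot,y)\|\ge c_m\log^{m-1}L$. Since $f(\cdot,y)=0$ for $y<-1$, Lemma 6(a) in the variable $y$ gives
$$C\|f\|\ge c_m\log^{m-1}L\cdot\log\frac{Y}{\sqrt Y+2}.\qquad∎$$

Now let $\varphi$ be a phase on $\mathbb T^m$. Let $k_N$ be the $2\pi$-periodic function equal to $(1-N|t|)_+$ on $[-\pi,\pi]$. Its Fourier coefficients satisfy
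$$0\le\hat k_N(n)\le\frac{\min(1,4N^2/n^2)}{2\pi N}\le\frac N{N^2+n^2}.$$
Therefore
$$f_N(x,y):=k_N(y-\varphi(x))\quad\text{satisfies}\quad\|f_N\|\le P_N(\varphi).\tag{3}$$
We may assume that these norms are finite, since otherwise $P_N=\infty$ for every $N$.

**Lemma 10.** *Let $x_0$ lie in the closure of the set of tips, and let $\chi\in A_c(\mathbb R^{m+1})$ equal $1$ near $(x_0,\varphi(x_0))$. Then $\|\chi f_N\|\ge c_m''\log^mN$ for all large $N$, where $c_m''>0$ depends only on $m$.*

*Proof.* Moving $x_0$ slightly, we may assume that it is a tip. After a change of variables $(x,y)\mapsto(x-x_0,\pm(y-\ell(x)))$, we may assume that $\varphi$ has a strict local minimum $\varphi(0)=0$.

Fix $b\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put $\chi_0(x,y)=b(|x|/r)\,b(y/r')$. Its norm depends only on $m$. Choose $r'<1$, and then $r$, so small that $\chi\chi_0=\chi_0$ and $0<\varphi(x)<r'$ for $0<|x|\le2r$. On the support of $\chi_0$ we have $f_N=(1-N|y-\varphi(x)|)_+$.

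Fix $0<h<\min_{r\le|x|\le2r}\varphi$. Extend $\varphi$ from $\{|x|\le2r\}$ to a continuous $\phi$ that tends to infinity and exceeds $h$ for $|x|\ge r$. Then the triple $\big((\chi_0f_N)(x,y/N),\,N\phi,\,Nh\big)$ is admissible. Corollary 9 gives $\|\chi_0\|\,\|\chi f_N\|\ge c_m'\log^m(Nh)$. ∎

Taking $\chi$ to be a translate of a fixed bump function and using (3) proves **Theorem 2(i)**.

## 4. The critical rate

**Lemma 11.** (a) *For $m=1$, every open interval on which $\varphi$ is not affine contains a tip.*

(b) *If $\varphi$ is differentiable at a tip $x_0$, then $x_0$ is a limit of other tips.*

*Proof.* Let $\phi$ be continuous on a closed ball $Q$. Each minimizer of $\phi(x)-s\cdot x$ on $Q$ is a subgradient at $s$ of the convex function $s\mapsto\max_Q(s\cdot x-\phi(x))$. So for almost every $s$ the minimizer $x_s$ is unique. If it is interior, it is a tip of $\phi$.

For (a), subtract a chord from $\varphi$ and change sign if necessary. This gives a function that vanishes at the ends of a subinterval $Q$ and is negative somewhere inside. Then $x_s$ is interior for small $s$.

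For (b), take $\phi=\pm(\varphi-\ell)$ with unique minimizer $x_0$ on a ball about $x_0$. Then $x_s\to x_0$ as $s\to0$. Since $\nabla\phi(x_0)=0$, we have $x_s\ne x_0$ for $s\ne0$. ∎

Lower bounds at different tips cannot simply be added. Indeed, $\varphi(qx)$ gives the same norms as $\varphi(x)$ for every integer $q\ge1$. Instead we encode the local norms of $f_N$ in a single function of bounded Wiener norm.

Assume that $P_N\le M\log^mN$ along a sequence $N\to\infty$, and restrict $N$ to that sequence. Fix a smooth $\theta$ on $\mathbb R^{m+1}$, supported in the unit ball and equal to $1$ near $0$. Put $\theta_r(z)=\theta(z/r)$ and $M'=M\|\theta\|$.

**Lemma 12.** *There are functions $\Psi_{N,r}\ge0$ on $\mathbb R^{m+1}$ and a constant $\kappa>0$ such that:*

(a) *$\|\Psi_{N,r}\|\le M'$;*

(b) *$\Psi_{N,r}(p)=0$ if $f_N$ vanishes on the ball of radius $r$ about $p$;*

(c) *if $x$ is in the closure of the tips and $r>0$, then $\Psi_{N,r}(x,\varphi(x))\ge\kappa$ for large $N$;*

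(d) *if $\varphi$ is affine on the ball of radius $r$ about $x$, then $\Psi_{N,r}(x,y)\to0$ as $N\to\infty$, for every $y$.*

*Proof.* Write $g=f_N/\log^mN=\sum_kc_ke^{ik\cdot z}$. The Fourier transform of $z\mapsto\theta_r(z)g(p+z)$ is
$$V(p,\zeta)=\sum_kc_k\hat\theta_r(\zeta-k)e^{ik\cdot p}.$$
Put $w(\zeta)=\sum_k|c_k||\hat\theta_r(\zeta-k)|$. Then $\|V(\cdot,\zeta)\|\le w(\zeta)$ and $\int w\le M'$. Define
$$\Psi_{N,r}(p)=\int_{w>0}\frac{|V(p,\zeta)|^2}{w(\zeta)}\,d\zeta .$$
Submultiplicativity gives (a).

Let $\rho(p)=\int|V(p,\zeta)|\,d\zeta=\|\theta_r(\cdot-p)\,g\|$. By Cauchy–Schwarz and $|V|\le w$,
$$\rho(p)^2/M'\le\Psi_{N,r}(p)\le\rho(p).$$
This gives (b), and with Lemma 10 it gives (c). Finally, $\|k_N(y-\ell(x))\|\le\|k_N\|=1$ for affine $\ell$. So in the situation of (d), $\rho(x,y)\le\|\theta\|/\log^mN$. ∎

**Proof of Theorem 2(ii).** Suppose the conclusion fails, so that Lemma 12 applies. By Lemma 11(b), in both cases there are tips $x_j\to x_0$ with $x_j\ne x_0$. Replacing $\varphi$ by $-\varphi$ if necessary, assume that $\varphi-\ell$ has a strict local minimum $0$ at $x_0$. Put $\lambda(x,y)=y-\ell(x)$ and $p_j=(x_j,\varphi(x_j))$. The numbers $\lambda(p_j)$ are eventually positive and tend to $0$.

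On a fixed neighbourhood of $p_0$, the function $f_N$ vanishes where $\lambda<-1/N$. Fix a smooth $\chi$, compactly supported in this neighbourhood and equal to $1$ near $p_0$. For small $r$, Lemma 12(b) shows that $\chi\Psi_{N,r}$ vanishes on $\{\lambda<-\delta\}$, where $\delta=1/N+r|\nabla\lambda|$.

Given $J$, choose $J$ points $p_j$ with $\chi(p_j)=1$ whose heights $\lambda(p_j)$ are positive and differ pairwise by factors greater than $3$. Take $r$ small and then $N$ large. Lemma 6(b), in the coordinates $(\lambda+\delta,x)$, gives
$$\kappa J\le C\sqrt J\,\|\chi\|M'.$$
This is false for large $J$. ∎

**Proof of Theorem 1.** Kahane proved (a)⇒(b), and (b)⇒(c) was noted in Section 1. Assume (c), so that Lemma 12 applies with $m=1$.

Let $\Sigma$ be the closed set of points near which $\varphi$ is not affine. By Lemma 11(a), $\Sigma$ is the closure of the set of tips. By Theorem 2(ii), no tip is a limit of other tips. Hence $\Sigma$ contains no interval.

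It remains to show that $\Sigma$ has no accumulation point. Suppose that $x_\infty$ is one. After a reflection, it is an accumulation point from the left. Since $\Sigma$ is closed and contains no interval, there are $x_j\in\Sigma$ increasing strictly to $x_\infty$, and $\delta_j>0$, with
$$(x_j,x_j+\delta_j)\cap\Sigma=\emptyset.$$
Pass to a subsequence with $x_\infty-x_{j+1}<\delta_j$. For odd $k\ge3$ and $j_1<\dots<j_k$ we then have
$$x_{j_1}-x_{j_2}+\dots+x_{j_k}\in(x_{j_1},\,x_{j_1}+\delta_{j_1}).\tag{4}$$
So these alternating sums lie outside $\Sigma$.

We use a Rudin–Shapiro recursion, as in Fournier [F]. Fix $J$, and put $b=J^{-1/2}$, $p_j=(x_j,\varphi(x_j))$ and $e_j(\xi)=e^{i\xi\cdot p_j}$. Define $U_0=0$, $V_0=1$ and
$$U_j=U_{j-1}+be_jV_{j-1},\qquad V_j=V_{j-1}-b\bar e_jU_{j-1}.$$
Then $|U_J|^2+|V_J|^2=(1+b^2)^J<4$, and
$$U_J=\sum_{k\text{ odd}}(-1)^{(k-1)/2}\,b^k\sum_{j_1<\dots<j_k\le J}e_{j_1}\bar e_{j_2}\cdots e_{j_k}.$$
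Integrating $U_J$ against the measure that represents $\Psi_{N,r}$ gives
$$\Big|\sum_{k\text{ odd}}(-1)^{(k-1)/2}\,b^k\sum_{j_1<\dots<j_k\le J}\Psi_{N,r}(p_{j_1}-p_{j_2}+\dots+p_{j_k})\Big|\le2M'.$$
Choose $r$ smaller than the distance from $\Sigma$ to the finitely many points (4) that occur, and let $N\to\infty$. The terms with $k\ge3$ tend to $0$ by Lemma 12(d). Lemma 12(c) leaves $\kappa\sqrt J\le2M'$, which is false for large $J$. ∎

## 5. Proof of the regularity theorem

As in [GK, S1], we refine a measure until it captures enough of the Fourier mass $\sum a_\xi$. In [S1], each refinement shrinks a Bohr set in all directions. We use a Gaussian measure and shrink it in one direction at a time. A variance estimate independent of the dimension (§5.3) shows that this suffices. Section 5.4 adapts the Chang-type argument of [S1].

Write $\hat G$ additively, and let $e_\xi$ be the character indexed by $\xi$. For a sufficiently large absolute constant $C_0$, put
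$$X=C_0K/\varepsilon,\qquad \tau=e^{-X^3},\qquad s_0=X^{-8},\qquad \eta=\frac{\varepsilon}{1000\log X}.$$

### 5.1 Frames

A *frame* consists of a homomorphism $\gamma:\mathbb Z^d\to\hat G$ and an inner product $\langle\cdot,\cdot\rangle$ on $\mathbb R^d$ whose norm $|\cdot|$ is at most the standard one. Let $\Delta$ be the volume of the unit cube for this inner product.

Start with $W_0=\{0\}$. As long as there is $n_i\in\ker\gamma\setminus W_{i-1}$ with
$$\operatorname{dist}(n_i,W_{i-1})\le X^6,\tag{5}$$
put $W_i=W_{i-1}+\mathbb Rn_i$. The final space $W$ contains every element of $\ker\gamma$ within distance $X^6$ of it. By induction on $i$, it is the smallest subspace with this property.

Let $E=W^\perp$, and let $L_\xi$ be the orthogonal projection of $\gamma^{-1}(\xi)$ to $E$. Each nonempty $L_\xi$ is a coset of $L_0$, and its points are more than $X^6$ apart. Let $v_\xi$ be a shortest vector in $L_\xi$, and put $\nu(\xi)=|v_\xi|$. Put $\nu(\xi)=\infty$ if $L_\xi$ is empty. The function $\nu$ is symmetric and subadditive.

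Let $\mathcal N=\{\xi:\nu(\xi)\le X^5\}$. Since $2X^5<X^6/2$,
$$v_{\xi-\xi'}=v_\xi-v_{\xi'}\qquad(\xi,\xi'\in\mathcal N).\tag{6}$$

We use two operations on frames.

* *Compression* along a unit vector $e\in E$ replaces $|z|^2$ by $|z|^2-\frac34\langle z,e\rangle^2$. It halves $\Delta$.
* *Extension* by $k$ characters adds $k$ basis vectors and maps them to these characters. The new vectors are orthonormal and orthogonal to $\mathbb R^d$. It leaves $\Delta$ unchanged.

Both operations preserve (5), so the new $W$ contains the old one. Hence neither increases any $\nu(\xi)$. We measure progress by
$$\Phi=\sum_\xi a_\xi\log\big(1+\min(\nu(\xi),X^5)^2\big)\in[0,\,11K\log X].$$

### 5.2 Gaussian measures

Consider a frame with $d\le X^2$. For $s\ge s_0$ and $w\in E$, put
$$\Theta_{s,w}(\xi)=\sum_{v\in L_\xi}e^{i\langle v,w\rangle-s|v|^2/2}.$$
This function is positive definite on $\hat G$. Indeed, the summand is the autocorrelation on $E$ of a multiple of $e^{i\langle v,w\rangle-s|v|^2}$. Its periodization is therefore an autocorrelation on $E/L_0$. We have pulled this back by the homomorphism $\xi\mapsto L_\xi$ on the subgroup $\gamma(\mathbb Z^d)$, and extended it by zero. By Bochner's theorem, $\Theta_{s,w}(\xi)=\int e_\xi\,d\mu_{s,w}$ for a positive measure $\mu_{s,w}$ on $G$.

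Every point of $L_\xi$ other than $v_\xi$ has length at least $X^6/2$. By comparing volumes, at most $(j+2)^d$ points have length less than $(j+1)X^6/2$. Hence
$$\big|\Theta_{s,w}(\xi)-e^{i\langle v_\xi,w\rangle-s\nu(\xi)^2/2}\big|\le\sum_{j\ge1}(j+2)^de^{-j^2X^4/8}\le\tau,\tag{7}$$
where the exponential on the left is read as $0$ if $L_\xi$ is empty.

Let $\beta$ be $\mu_{1,0}$ normalized to have mass $1$. Then
$$0\le\hat\beta(\xi):=\int e_\xi\,d\beta=e^{-\nu(\xi)^2/2}+O(\tau).\tag{8}$$

**Claim.** *If $\operatorname{Var}_\beta f>\varepsilon$ for some $f\in\mathcal F$, then either some compression decreases $\Phi$ by at least $3\eta/4$, or some extension by $k\ge1$ characters decreases $\Phi$ by at least $c\varepsilon k$.*

We prove the claim in §§5.3–5.4. Fix such an $f$.

### 5.3 Short frequencies

After compression along $e$, the new value of $\nu(\xi)^2$ is at most $|v_\xi|^2-\frac34\langle v_\xi,e\rangle^2$. Since $\log(1-x)\le-x$, the first alternative of the claim holds unless
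$$\sum_{\xi\in\mathcal N}a_\xi\frac{\langle v_\xi,e\rangle^2}{1+|v_\xi|^2}\le\eta\quad\text{for every unit vector }e\in E.\tag{9}$$
Assume (9). Define smooth real functions on $E$ by
$$U_s(w)=\sum_{\xi\in\mathcal N}\hat f(\xi)\,e^{i\langle v_\xi,w\rangle-s|v_\xi|^2/2},\qquad s_0\le s\le2.$$
By (7), $U_s(w)$ differs from $\int f\,d\mu_{s,w}$ by at most $K(\tau+e^{-X^2/2})$. The positive measure $\mu_{s,w}$ has mass at most $1+\tau$. Thus $|U_s|\le2$.

Since $(1+r)e^{-sr/2}\le2/s$ for $r\ge0$, (9) gives $|\partial_e^2U_s|\le2\eta/s$ for every unit vector $e$. Landau's inequality $\|h'\|_\infty^2\le4\|h\|_\infty\|h''\|_\infty$, applied on each line, now gives
$$|\nabla U_s|^2\le16\eta/s.$$

Let $Z$ be a standard Gaussian vector in $E$. Expanding the squares shows that, for $0\le t\le1$,
$$\frac d{dt}\,\mathbb E\,U_{s_0+1-t}(\sqrt t\,Z)^2=\mathbb E\,|\nabla U_{s_0+1-t}(\sqrt t\,Z)|^2.$$
Also $U_{s_0+1}(0)=\mathbb E\,U_{s_0}(Z)$. Integrating in $t$, we get
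$$\operatorname{Var}U_{s_0}(Z)\le16\eta\log(1+X^8)\le\varepsilon/5.$$

Define the real function $g=\sum_{\xi\in\mathcal N}\hat f(\xi)e^{-s_0\nu(\xi)^2/2}e_\xi$ on $G$. By (6) and (8),
$$\begin{aligned}\operatorname{Var}_\beta g&=\sum_{\xi,\xi'\in\mathcal N}\hat g(\xi)\overline{\hat g(\xi')}\big(\hat\beta(\xi-\xi')-\hat\beta(\xi)\hat\beta(\xi')\big)\\&=\operatorname{Var}U_{s_0}(Z)+O(K^2\tau)\le\varepsilon/4.\end{aligned}$$
By Cauchy–Schwarz, $\operatorname{Cov}_\beta(g,f)\le\frac12\operatorname{Var}_\beta f$. Therefore
$$\operatorname{Cov}_\beta(f-g,f)\ge\varepsilon/2.\tag{10}$$

### 5.4 Long frequencies

Put $b_\xi=|\int fe_\xi\,d\beta|$, and expand $f-g$ in (10) as a Fourier series. The terms with $\nu(\xi)<X^3$ contribute at most $KX^{-2}$. Each other term is at most $a_\xi(b_\xi+O(\tau))$ in modulus. The sum of $a_\xi b_\xi$ over $b_\xi<1/X$ is at most $K/X=\varepsilon/C_0$. So there is a finite set $S$ with
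$$\nu(\xi)\ge X^3\ \text{ and }\ b_\xi\ge1/X\ \text{ on }S,\qquad\sum_{\xi\in S}a_\xi b_\xi\ge\varepsilon/4.\tag{11}$$

Go through $S$ in order of decreasing $b_\xi$. Select $\xi$ if $\nu(\xi-\lambda)>X^2$ for every $\{-1,0,1\}$-combination $\lambda$ of the elements already selected. The first element is always selected. Call the selected elements $\lambda_1,\lambda_2,\dots$. By (8), $\hat\beta=O(\tau)$ at each of their nontrivial $\{-1,0,1\}$-combinations. We show that
$$\sum_jb_{\lambda_j}\le C\log X.\tag{12}$$

First consider $\lambda_1,\dots,\lambda_k$ with $k\le X^2$. Choose $|\sigma_j|=1$ with $\sigma_j\int fe_{\lambda_j}d\beta=b_{\lambda_j}$, and put
$$R_z=\prod_{j\le k}\big(1+z\operatorname{Re}(\sigma_je_{\lambda_j})\big),\qquad Q(z)=\int fR_z\,d\beta.$$
Then $Q$ is a polynomial with $Q'(0)=\sum_{j\le k}b_{\lambda_j}$.

For $z\in[-1,1]$ we have $R_z\ge0$ and $\int R_z\,d\beta=1+O(3^k\tau)\le2$. So $|Q(z)|\le2$ there. For complex $|z|\le1$, expanding the product and using $\hat\beta\ge0$ gives
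$$\Big|\int e_\xi R_z\,d\beta\Big|\le\int e_\xi\prod_{j\le k}(1+\operatorname{Re}e_{\lambda_j})\,d\beta\le\int\prod_{j\le k}(1+\operatorname{Re}e_{\lambda_j})\,d\beta\le2.$$
So $|Q|\le2K$ on the unit disc. The maximum principle on each half-disc yields
$$\log|Q(z)|\le\log2+\frac2\pi\Big|\arg\frac{1+z}{1-z}\Big|\log K.$$
Thus $|Q|\le C$ on the circle $|z|=1/\log X$, and Cauchy's estimate gives $Q'(0)\le C\log X$.

Since $b_{\lambda_j}\ge1/X$, it follows that $k\le CX\log X<\lfloor X^2\rfloor$. Hence fewer than $\lfloor X^2\rfloor$ elements were selected in all, and (12) holds.

Let $S_t=\{\xi\in S:b_\xi\ge t\}$, and let $k_t$ be the number of selected elements in $S_t$. By (11) and (12),
$$\int_0^1\sum_{\xi\in S_t}a_\xi\,dt\ge\frac\varepsilon4,\qquad\int_0^1k_t\,dt\le C\log X.$$
So for some $t$ we have $k_t\ge1$ and $\sum_{\xi\in S_t}a_\xi\ge c\varepsilon k_t/\log X$.

Extend the frame by these $k_t$ elements. By the selection rule, every $\xi\in S_t$ now has $\nu(\xi)\le X^2+k_t\le2X^2$. Before the extension it had $\nu(\xi)\ge X^3$. So $\Phi$ decreases by at least $\log X\sum_{\xi\in S_t}a_\xi\ge c\varepsilon k_t$. This proves the claim.

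### 5.5 Conclusion

Start with $d=0$ and $\Delta=1$, and apply the claim repeatedly. The total decrease of $\Phi$ is at most $11K\log X$. Thus $d\le CX\log X\le X^2$ throughout, and there are at most $CX\log^2X$ compressions. The process stops at a frame with
$$d\le CX\log X,\qquad\Delta\ge e^{-CX\log^2X},\qquad\operatorname{Var}_\beta f\le\varepsilon\ \text{ for all }f\in\mathcal F.$$
Since $\mathcal F$ is translation invariant, (i) holds. Integrating (i) in $x$ gives $\sum|\hat f|^2(1-\hat\beta^2)\le\varepsilon$. Since $(1-\hat\beta)^2\le1-\hat\beta^2$, this gives (iii).

It remains to construct $B$. Let $\iota:G\to\mathbb T^d$ be dual to $\gamma$, so that $e_{\gamma(n)}(x)=e^{i\,\iota(x)\cdot n}$ with the standard dot product. Put
$$\mathcal E=\{z\in\mathbb R^d:\ |z\cdot v|\le X^{-6}|v|\ \text{ for all }v\in\mathbb R^d\}.$$
This ellipsoid lies in the standard ball of radius $X^{-6}$, so it embeds in $\mathbb T^d$. Its volume is $\Delta$ times the volume of that ball, hence at least $\Delta X^{-7d}$.

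Let $B=\iota^{-1}(\mathcal E)$. By averaging, some translate of $\frac12\mathcal E$ has a preimage of measure at least $(4\pi)^{-d}\Delta X^{-7d}$. Differences of points of that preimage lie in $B$. Hence $|B|\ge e^{-CX\log^2X}$, which is the required bound.

Let $t\in B$, with $\iota(t)$ represented by $z\in\mathcal E$. Each vector $n_i$ in (5) satisfies $z\cdot n_i\in2\pi\mathbb Z$. If $z$ annihilates $W_{i-1}$, then $|z\cdot n_i|\le1$ by (5), so $z\cdot n_i=0$. Thus $z$ annihilates $W$, and $|e_\xi(t)-1|\le X^{-6}\nu(\xi)$ for all $\xi$. By (8),
$$|u(x+t)-u(x)|\le\sum_\xi a_\xi\hat\beta(\xi)\,|e_\xi(t)-1|\le KX^{-6}+O(K\tau)\le\varepsilon.$$
This proves (ii), and with it Theorem 5. ∎

## 6. Applications of the regularity theorem

**Proof of Theorem 4.** We may assume $A\neq\emptyset$, so that $\|1_A\|\ge1$. Apply Theorem 5 with $f=1_A$, $a_\xi=|\hat f(\xi)|$, $K=2\|1_A\|$ and $\varepsilon=\alpha/4\le1/8$.

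Part (i) says that $u(1-u)\le\varepsilon$ everywhere. So at each point either $u\le2\varepsilon$ or $u\ge1-2\varepsilon$. Suppose that $B$ contains some $t\ne0$. Since $t$ generates the group, (ii) forces the same alternative at every point. This is impossible, because $u$ has mean $\alpha$.

Hence $|B|\le1/p$, and so $\log p\le C(K/\varepsilon)\log^2(K/\varepsilon)$. Therefore $K/\varepsilon\ge c\log p/(\log\log p)^2$. ∎

**Proof of Theorem 3.** Subtracting an integer multiple of $x$, we may assume that $\varphi$ is periodic. Let $h=\max\varphi-\min\varphi>0$. Choose $0<\varepsilon\le1/8$ such that $\int_E|\varphi'|\,dx\le h/16$ whenever $E\subset\mathbb T$ has Haar measure at most $8\varepsilon$.

Let $g=e^{in\varphi}$ and $K=2\|g\|$, which we may assume finite. Apply Theorem 5 with $a_\xi=\frac12(|\hat g(\xi)|+|\hat g(-\xi)|)$, so that $\operatorname{Re}g$ and $\operatorname{Im}g$ lie in $\mathcal F$. Then $u(x)=\int g(x+y)\,d\beta(y)$ satisfies
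$$1-|u|^2\le2\varepsilon,\qquad|u(x+t)-u(x)|\le2\varepsilon\quad(t\in B),\qquad\int_{\mathbb T}|u-g|^2\le2\varepsilon.$$
In particular $|u|\ge1/2$. Write $u=|u|e^{i(kx+\psi(x))}$, where $k\in\mathbb Z$ and $\psi$ is periodic and absolutely continuous.

*The oscillation of $\psi$ is at most $4/|B|$.* For $t\in B$, the quotient $u(x+t)/u(x)$ stays within $1/2$ of $1$. So $\psi(\cdot+t)-\psi$ has oscillation less than $2$. It has mean zero, so it is bounded by $2$. Raikov's inequality [R] states that $|S+T|\ge\min(1,|S|+|T|)$ for nonempty closed $S,T\subset\mathbb T$. Hence every point of $\mathbb T$ is a sum of $\lceil1/|B|\rceil$ elements of $B$, and the bound follows.

*Comparison with $n\varphi$.* Put $w=kx+\psi-n\varphi$, and let $I$ be the length of the interval $w([0,2\pi])$. The set $E=\{|u-g|>1/2\}$ has Haar measure at most $8\varepsilon$. Off $E$, the values of $w$ lie in $[-\pi/6,\pi/6]+2\pi\mathbb Z$. All other values of $w$ are taken on $E$, so
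$$\frac56I-\frac\pi3\le\int_E|w'|\,dx\le\int_E\big(2|u'|+n|\varphi'|\big)\,dx\le\frac{3nh}{16}.$$
The last step uses $|u'(x)|\le n\int|\varphi'(x+y)|\,d\beta(y)$. Thus $I\le nh/4+2$.

Also $2\pi|k|=|w(2\pi)-w(0)|\le I$. Taking oscillations on $[0,2\pi]$ in $n\varphi=kx+\psi-w$ gives $nh\le2I+4/|B|$. Hence $nh\le16/|B|$. By the lower bound on $|B|$, we get $\log n\le C_\varphi K\log^2K$, and the theorem follows. ∎
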